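# AREA LAW AT A QUANTUM CRITICAL POINT BY HEAT KERNEL METHODS.

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the quantum Ising model and the quartic anharmonic crystal, we bound the entanglement entropy of a region by the sum of the local susceptibilities along its boundary. In dimension $d\geq 3$, this gives the area law for the ground state up to and including the critical coupling, with an explicit constant. In dimension two, we obtain it up to a logarithm for the nearest neighbour Ising model, and without loss for a class of power law couplings. The proof applies a maximum principle, in a number of variables tending to infinity, to the logarithm of a doubled heat kernel.

## 1. Introduction.

The area law asserts that, in the ground state of a lattice system, the entanglement between a region and its complement is at most proportional to their common boundary (see the review [11]). It has been studied intensively, but the general proofs rely on a spectral gap. Our purpose is to prove it for interacting models at their critical point, where the gap closes.

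A vector $\Phi$ of a tensor product $\mathcal K_1\otimes\mathcal K_2$ can be regarded as an operator from $\mathcal K_2$ to $\mathcal K_1$. Let $\|\Phi\|_2$ be its Hilbert–Schmidt norm, $\|\Phi\|_1$ its trace norm, and $\lambda_i$ its singular values. If $\|\Phi\|_2=1$, the entanglement entropy and the Rényi entropy of order $1/2$ are
$$S=-\sum_i\lambda_i^2\ln\lambda_i^2,\qquad S_{1/2}=2\ln\sum_i\lambda_i=2\ln\|\Phi\|_1 .\tag{1.1}$$
By concavity of the logarithm, $S\leq S_{1/2}$. We shall estimate $S_{1/2}$.

In the presence of a gap, the area law is due to Hastings [17] for chains. It is preserved along gapped paths in any dimension (Van Acoleyen, Mariën and Verstraete [26]). For gapped systems in dimension two, see Anshu, Arad and Gosset [3], and the recent approximation theorem [23]. None of these results is uniform as the gap closes. For the Ising chain in a strong field, Grimmett, Osborne and Scudo [16] gave a proof by path integrals.

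Without a gap, the law is known for free bosons in a half-space [8], and for special states which satisfy it by construction [27]. It fails by a logarithm for free fermions [28]. There are also bounds conditional on the density of states or on the specific heat [21], [7]. At the Ising critical point in dimension $d\geq2$, it is predicted by field theory [22] and supported by numerical work [18]. We know of no earlier proof, even with a logarithmic loss.

Let us describe the models. For a finite set $\Lambda$, the Hilbert space is $L^2(\Sigma^\Lambda)$, and $q_x$ is the multiplication by the coordinate of index $x$. The Hamiltonian is
$$H=\sum_{x\in\Lambda}(h_x-b_xq_x)-\sum_{\{x,y\}\subset\Lambda}J_{xy}\,q_xq_y ,\tag{1.2}$$
where $J_{xy}\geq0$ and the $b_x$ are real numbers of arbitrary signs. We consider two cases.

* *Ising model:* $\Sigma=\{-1,1\}$ and $h_x=-\gamma\sigma^1_x$, where $\sigma_x^1$ flips the spin at $x$ and $\gamma>0$.
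* *Crystal:* $\Sigma=\mathbb R$ and $h_x=-\frac{\hbar^2}{2}\partial_x^2+gq_x^4+rq_x^2$, where $g>0$ and $r\in\mathbb R$.

The spectrum of $H$ is discrete and its lowest eigenvalue is simple. Let $\Phi_\infty$ be the normalized positive ground state. For $\beta<\infty$, let $\Phi_\beta\in L^2(\Sigma^\Lambda\times\Sigma^\Lambda)$ be the normalized kernel of $e^{-\beta H/2}$. It is a purification of the Gibbs state. For $A\subset\Lambda$ and $0<\beta\leq\infty$, we write $S(A,\beta)$ and $S_{1/2}(A,\beta)$ for the entropies of $\Phi_\beta$, when the variables indexed by $A$ (both copies if $\beta<\infty$) are separated from the others.

Let $H^0$ be the operator (1.2) with $b=0$. We set
$$G_{xy}(s)=\frac{{\rm Tr}\big(e^{-(\beta-s)H^0}q_x\,e^{-sH^0}q_y\big)}{{\rm Tr}\,e^{-\beta H^0}},\qquad G_x=G_{xx},\qquad \chi_x(\beta)=\int_0^\beta G_x(s)\,ds .\tag{1.3}$$
For $\beta=\infty$, this means $G_{xy}(s)=\langle q_x\Phi^0,e^{-s(H^0-E_0)}q_y\Phi^0\rangle$, where $\Phi^0$ is the ground state of $H^0$ and $E_0$ its energy. We call $\chi_x$ the local susceptibility. The first result involves no geometry.

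**Theorem 1.1.** *For both models, for all couplings $J_{xy}\geq0$, all fields $b_x$, all $A\subset\Lambda$ and all $0<\beta\leq\infty$, we have*
$$S_{1/2}(A,\beta)\leq\sum_{x\in A,\ y\in\Lambda\setminus A}J_{xy}\big(\chi_x(\beta)+\chi_y(\beta)\big).\tag{1.4}$$

For two weakly coupled Ising spins with $b=0$ and $\beta=\infty$, the two sides are $J/2\gamma$ and $J/\gamma$ to first order in $J$. In the Ising case, $\chi_x(\infty)$ is at most the inverse of the gap of $H^0$, so (1.4) is an area law on every graph. For general gapped Hamiltonians, no such bound holds [1]. The main point, however, is that $\chi_x$ may remain bounded when the gap closes.

Now let the lattice be $\mathbb Z^d$. For $z\neq0$, let $j(z)$ be either the indicator function of $|z|_1=1$ (nearest neighbours), or $|z|_1^{-d-\alpha}$ with $0<\alpha<2$. We set
$$\varepsilon(k)=\sum_{z\neq0}j(z)(1-\cos k\cdot z),\qquad W=\int_{[-\pi,\pi]^d}\frac{dk}{(2\pi)^d\,\varepsilon(k)},\qquad |\partial A|=\sum_{x\in A,\ y\in\Lambda\setminus A}j(x-y).\tag{1.5}$$
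In the first case, $\varepsilon(k)$ is comparable to $|k|^2$, so $W$ is finite if $d\geq3$, and $|\partial A|$ is the number of edges which are cut. In the second case, $\varepsilon(k)$ is comparable to $|k|^\alpha$, so $W$ is finite if $\alpha<d$. If moreover $\alpha>1$, then $|\partial A|$ is at most a constant times the number of edges of $\mathbb Z^d$ leaving $A$.

The critical coupling is defined by long range order. On the torus $(\mathbb Z/L\mathbb Z)^d$, with $L$ even, take the couplings $Jj^L(x-y)$, where $j^L$ is the periodization of $j$. Set
$$m_L(\beta,J)=L^{-2d}\sum_{x,y}G_{xy}(0),\qquad J_c(\beta)=\sup\Big\{J\geq0:\ \liminf_{L\to\infty}m_L(\beta,J)=0\Big\}.\tag{1.6}$$
The quantum critical point is $J_c(\infty)$. For the nearest neighbour Ising model it is positive and finite (see Björnberg and Grimmett [6]). Our hypothesis is the following.

$(H_\beta)$ *The set $\Lambda$ is a finite subset of $\mathbb Z^d$, and there is a real number $J$, with $0<J\leq J_c(\beta)$, such that $0\leq J_{xy}\leq Jj(x-y)$ for all $x\neq y$ in $\Lambda$.*

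The critical model itself satisfies this hypothesis.

**Theorem 1.2.** *For both models, if $(H_\infty)$ holds and $W<\infty$, we have, for all fields $b_x$ and all $A\subset\Lambda$,*
$$S(A,\infty)\leq S_{1/2}(A,\infty)\leq W\,|\partial A| .\tag{1.7}$$

The constant does not depend on $\gamma$, $\hbar$, $g$, $r$, or on the shape of $A$. For nearest neighbours in dimension three, $W=0.2527\ldots$ In dimension two, the theorem gives the area law for the power law couplings with $1<\alpha<2$. For nearest neighbours in dimension two, $W$ is infinite, and we lose a logarithm.

**Theorem 1.3.** *There is an absolute constant $C$ such that, for the nearest neighbour Ising model in dimension two, if $(H_\infty)$ holds, we have, for all fields $b_x$ and all $A\subset\Lambda$,*
$$S(A,\infty)\leq S_{1/2}(A,\infty)\leq C\,|\partial A|\,\ln(2+|A|).\tag{1.8}$$

These bounds are uniform in $\Lambda$. By lower semicontinuity, they pass to all trace norm limits of the reduced density matrix of a finite set $A$.

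At positive temperature, the general bounds for the mutual information $I(A:\Lambda\setminus A)$ of the Gibbs state grow like a power of $\beta$ (see [29], [20]). For our models this growth does not occur.

**Theorem 1.4.** *For both models, if $\beta<\infty$, if $(H_\beta)$ holds and $W<\infty$, we have, for all fields $b_x$ and all $A\subset\Lambda$,*
$$S_{1/2}(A,\beta)\leq2W|\partial A|,\qquad I(A:\Lambda\setminus A)\leq4W|\partial A| .\tag{1.9}$$

Two questions are not settled here. We obtain no area law in the ordered phase $J>J_c$. We also do not remove the logarithm in (1.8). By Theorem 1.1, it would disappear if $\chi_x(\infty)$ were bounded at the critical point, as the predicted positivity of the anomalous dimension would imply.

The method has points in common with the work of Amour, Cancelier, Lévy-Bruhl and Nourrigat [2] on correlations at high temperature. They write a heat kernel as $e^{-\psi}$, and estimate $\psi$ by a maximum principle whose constants do not depend on the number of variables. They also double the variables, and separate two subsets by switching off their interaction. Analogous steps appear here for a heat equation whose variables are external fields along the boundary of $A$, at all imaginary times. It turns out that the entanglement is controlled by the mixed second derivatives of the logarithm of the doubled kernel.

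In [2], second derivatives are bounded under a smallness condition on $\beta$. We use instead the inequality of Ding, Song and Sun [9], which is available at all temperatures. The Gaussian decoupling is the Hubbard–Stratonovich transformation, in a continuous form related to Eldan's stochastic localization [12]. Bauerschmidt and Dagallier [4] combined such a decoupling with [9] to prove logarithmic Sobolev inequalities up to the critical point. The infrared estimates which we use are classical.

Section 2 contains the maximum principle. It is applied to classical ferromagnets in section 3, and Theorem 1.1 is deduced in section 4. Theorems 1.2 and 1.4 are proved in section 5, and Theorem 1.3 in section 6.

## 2. A maximum principle for the trace norm.

In this section, $\mathcal K_1$ and $\mathcal K_2$ are real separable Hilbert spaces. We consider a smooth map $\Psi$ from $[0,1]\times\mathbb R^N$ to $(\mathcal K_1\otimes\mathcal K_2)\setminus\{0\}$, which satisfies
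$$\partial_s\Psi(s,w)=\tfrac12\Delta_w\Psi(s,w).\tag{2.1}$$
We assume that $\Psi$ and its derivatives of order at most two in $w$ are bounded in norm by $Ce^{C|w|^{4/3}}$. The value of $C$ plays no role. Doubling the variable $w$, we set
$$Q_e(s,w)=\partial_{w_e}\partial_{w'_e}\ln\big\langle\Psi(s,w),\Psi(s,w')\big\rangle\Big|_{w'=w},\qquad Q=\sum_{e=1}^NQ_e .\tag{2.2}$$

**Proposition 2.1.** *Assume that $\Psi(0,w)$ is a product vector for each $w$, and that $Q\leq M$ on $[0,1]\times\mathbb R^N$. Then*
$$\|\Psi(1,0)\|_1\leq e^{M/2}\,\|\Psi(1,0)\|_2 .\tag{2.3}$$

*Proof.* Let $v=\|\Psi\|_2$ and $\partial_e=\partial_{w_e}$. By (2.2) and the Cauchy–Schwarz inequality,
$$Q_e=v^{-2}\|\partial_e\Psi\|_2^2-v^{-4}\langle\Psi,\partial_e\Psi\rangle^2\geq0 .$$
Differentiating $v^2=\langle\Psi,\Psi\rangle$, we find
$$v\,\partial_ev=\langle\Psi,\partial_e\Psi\rangle,\qquad v\,\partial_e^2v=\langle\Psi,\partial_e^2\Psi\rangle+Q_ev^2,\qquad v\,\partial_sv=\tfrac12\langle\Psi,\Delta\Psi\rangle .$$
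Since $0\leq Q_e\leq M$, the functions $v$, $\partial_ev$, $\partial_e^2v$ and $\partial_sv$ satisfy growth bounds of the same type as $\Psi$. Moreover,
$$\partial_sv=\tfrac12\Delta v-\tfrac12Qv .\tag{2.4}$$
In other words, $\psi=-\ln v$ solves $\partial_s\psi-\frac12\Delta\psi=\frac12Q-\frac12|\nabla\psi|^2$. This is an equation of the type studied in [2], with the potential $Q/2$.

We use the maximum principle in its integral form. Let $\xi$ be a standard Gaussian vector of $\mathbb R^N$, and let $f(s)=\mathbb E\,v(s,\sqrt{1-s}\,\xi)$. By the growth bounds, $f$ is continuous on $[0,1]$ and, for $s<1$, we may differentiate under the integral and integrate by parts. Therefore
$$f'(s)=\mathbb E\big[(\partial_sv-\tfrac12\Delta v)(s,\sqrt{1-s}\,\xi)\big]\geq-\tfrac M2f(s).$$
It follows that
$$\mathbb E\,\|\Psi(0,\xi)\|_2=f(0)\leq e^{M/2}f(1)=e^{M/2}\|\Psi(1,0)\|_2 .\tag{2.5}$$
The same computation, applied to $\Psi$ and to (2.1), gives $\Psi(1,0)=\mathbb E\,\Psi(0,\xi)$. The two norms coincide on product vectors. Hence, by the triangle inequality,
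$$\|\Psi(1,0)\|_1\leq\mathbb E\,\|\Psi(0,\xi)\|_1=\mathbb E\,\|\Psi(0,\xi)\|_2 .$$
With (2.5), this proves (2.3). $\square$

## 3. Doubling of variables for a classical ferromagnet.

*1. Correlation inequalities.* By a *ferromagnet* on a finite set $X$, we mean a function on $\Sigma^X$ of the form
$$\mathcal E(\sigma)=\sum_{u\in X}\big(g_u\sigma_u^4+r_u\sigma_u^2-a_u\sigma_u\big)-\sum_{\{u,v\}\subset X}K_{uv}\sigma_u\sigma_v ,\tag{3.1}$$
where $g_u>0$, $K_{uv}\geq0$, and $r_u$, $a_u$ are real. If $\Sigma=\{-1,1\}$, the terms containing $g_u$ and $r_u$ are constant, and integrals mean sums. We write ${\rm Cov}$ for the covariance under the probability measure proportional to $e^{-\mathcal E}d\sigma$. We write $\langle\cdot\rangle^0$ for the mean value when all the fields $a_u$ are replaced by $0$. We shall use two known results.

**(G)** *The function $\langle\sigma_u\sigma_v\rangle^0$ is nonnegative, nondecreasing in each coupling $K$, and nonincreasing in each coefficient $r$.* These are the Griffiths inequalities (see Ginibre [15]).

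**(DSS)** *For all real fields $a$, and all $u$ and $v$, we have ${\rm Cov}(\sigma_u,\sigma_v)\leq\langle\sigma_u\sigma_v\rangle^0$.* For $\Sigma=\{-1,1\}$ this is proved in [9]. It extends to $\Sigma=\mathbb R$ by the approximation of Simon and Griffiths [25], as in the second paper of [4].

*2. The doubled system.* Given $X_0\subset X$, we set
$$\Psi(\sigma_{X_0})=\int e^{-\mathcal E(\sigma)}\,d\sigma_{X\setminus X_0}.\tag{3.2}$$
Let $\widetilde X$ be the union of two copies of $X$, glued along $X_0$. The second copy of $u$ is denoted by $u'$, so $u'=u$ if $u\in X_0$. A configuration on $\widetilde X$ is a pair $(\sigma,\sigma')$ of configurations which agree on $X_0$. The function $\mathcal E(\sigma)+\mathcal E(\sigma')$ is a ferromagnet on $\widetilde X$, which we call the double of $\mathcal E$. Its partition function is $\|\Psi\|_2^2$. In the double, we set
$$\Gamma_u=\langle\sigma_u\sigma_{u'}\rangle^0 .$$
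For each real polynomial $F$, we have
$$\langle F(\sigma)F(\sigma')\rangle^0\geq0,\tag{3.3}$$
since, after integration over the variables outside $X_0$, the integrand is a square.

*3. Splitting the set $X$.* A partition $X=X^1\cup X^2$ induces a partition of $X_0$. Thus $\Psi$ becomes an element of a tensor product, and $\|\Psi\|_1$ is defined.

**Proposition 3.1.** *With these notations,*
$$2\ln\frac{\|\Psi\|_1}{\|\Psi\|_2}\leq2\sum_{u\in X^1,\ v\in X^2}K_{uv}(\Gamma_u+\Gamma_v).\tag{3.4}$$

*Proof.* For each $e=(u,v)\in X^1\times X^2$, let $\ell_e(\sigma)=\sqrt{K_{uv}}\,(\sigma_u+\sigma_v)$. For $s\in[0,1]$ and $w=(w_e)$, we set
$$\mathcal E_{s,w}=\mathcal E+\frac{1-s}2\sum_e\ell_e^2-\sum_ew_e\ell_e .$$
This is again a ferromagnet. The couplings between $X^1$ and $X^2$ are multiplied by $s$, the coefficients $r_u$ do not decrease, and the fields are modified.

Let $\Psi(s,w)$ be defined by (3.2) for $\mathcal E_{s,w}$. It satisfies (2.1), because $e^{-\mathcal E_{s,w}}$ does. The growth bounds of section 2 follow from the inequality $\mathcal E_{s,w}(\sigma)\geq c|\sigma|^4-C-C|w||\sigma|$. We have $\Psi(1,0)=\Psi$. For $s=0$ the two subsets do not interact, so $\Psi(0,w)$ is a product vector.

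The scalar product $\langle\Psi(s,w),\Psi(s,w')\rangle$ is the partition function of $\mathcal E_{s,w}(\sigma)+\mathcal E_{s,w'}(\sigma')$. Therefore $Q_e(s,w)$ is the covariance of $\ell_e(\sigma)$ and $\ell_e(\sigma')$ in the double of $\mathcal E_{s,w}$. We expand it into four covariances of spins. We apply (DSS) to each of them to remove the fields, and then (G) to replace $s$ by $1$. We obtain, in the double of $\mathcal E$,
$$Q_e(s,w)\leq K_{uv}\big\langle(\sigma_u+\sigma_v)(\sigma_{u'}+\sigma_{v'})\big\rangle^0\leq2K_{uv}(\Gamma_u+\Gamma_v).$$
The last inequality is (3.3) for $F=\sigma_u-\sigma_v$. The bound does not depend on $(s,w)$, so Proposition 2.1 gives (3.4). $\square$

## 4. Proof of Theorem 1.1.

*First step: discretization of the heat kernel.* Let $\beta<\infty$. We write $H=\mathcal T+\mathcal V$, where $\mathcal T$ is $-\gamma\sum\sigma^1_x$ or $-\frac{\hbar^2}2\sum\partial_x^2$, and $\mathcal V$ is a multiplication operator. For $n\geq1$, we set $\delta=\beta/2n$ and
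$$U_n=\big(e^{-\delta\mathcal V/2}e^{-\delta\mathcal T}e^{-\delta\mathcal V/2}\big)^n .$$
Up to a constant factor, the kernel of $U_n$ is the function (3.2) for a ferromagnet on
$$X=\Lambda\times\{0,\dots,n\},\qquad X_0=\Lambda\times\{0,n\}.$$
The coupling between $(x,i)$ and $(y,i)$ is $c_i\delta J_{xy}$, where $c_0=c_n=\frac12$ and $c_i=1$ otherwise. The coupling $\kappa>0$ between $(x,i)$ and $(x,i+1)$ is given by $e^{-2\kappa}=\tanh(\delta\gamma)$ for the Ising model, and by $\kappa=(\delta\hbar^2)^{-1}$ for the crystal. The fields are $c_i\delta b_x$.

The double lives on $\Lambda\times(\mathbb Z/2n\mathbb Z)$. It is invariant under translations of $i$, and the second copy of $(x,i)$ is $(x,-i)$. We set
$$G^{(n)}_{xy}(i\delta)=\langle\sigma_{x,0}\,\sigma_{y,i}\rangle^0,\qquad\text{so that}\qquad\Gamma_{(x,i)}=G_{xx}^{(n)}(2i\delta).\tag{4.1}$$

**Lemma 4.1.** *For fixed $\Lambda$ and $\beta$, $U_n$ tends to $e^{-\beta H/2}$ in the Hilbert–Schmidt norm. The functions $G^{(n)}_{xy}$ are uniformly bounded, and $G^{(n)}_{xy}(s_n)\to G_{xy}(s)$ if $s_n\to s$.*

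*Proof.* For the Ising model, this is the Lie product formula for matrices. For the crystal, let $p(a-a')$ be the kernel of $e^{-\beta\mathcal T/2}$, and let $\omega$ be the associated Brownian bridge from $a$ to $a'$. Then
$$U_n(a,a')=p(a-a')\ \mathbb E\exp\Big(-\delta\sum_ic_i\mathcal V(\omega(i\delta))\Big).$$
The Riemann sums converge for every continuous path, and the limit is the Feynman–Kac formula for $e^{-\beta H/2}$ (see [24]). Since $\mathcal V(q)\geq|q|-C$, the exponential is at most
$$C\exp\Big(-\tfrac\beta2|a|+\tfrac\beta2\sup_t|\omega(t)-a|\Big).$$
The first assertion follows by dominated convergence. For $G^{(n)}_{xy}$ we argue in the same way with Brownian loops of length $\beta$. The corresponding majorant remains integrable after multiplication by $\sup_t|\omega(t)|^2$. $\square$

*Second step: positive temperature.* We apply Proposition 3.1 with $X^1=A\times\{0,\dots,n\}$. The only couplings between $X^1$ and $X^2$ are the $c_i\delta J_{xy}$ with $x\in A$ and $y\notin A$. By (4.1),
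$$2\ln\frac{\|U_n\|_1}{\|U_n\|_2}\leq2\sum_{x\in A,\ y\notin A}J_{xy}\sum_{i=0}^nc_i\delta\,\big(G^{(n)}_{xx}+G^{(n)}_{yy}\big)(2i\delta).$$
Here the trace norm refers to the separation of the variables indexed by $A$ from the others. It is lower semicontinuous for the Hilbert–Schmidt norm. By Lemma 4.1, we obtain
$$S_{1/2}(A,\beta)\leq2\sum_{x\in A,\ y\notin A}J_{xy}\int_0^{\beta/2}(G_x+G_y)(2s)\,ds ,$$
which is (1.4).

*Third step: the ground state.* As $\beta\to\infty$, the vector $\Phi_\beta$ tends to $\Phi_\infty\otimes\Phi_\infty$. The singular values of this vector are the products of two singular values of $\Phi_\infty$. Hence
$$2S_{1/2}(A,\infty)\leq\liminf_{\beta\to\infty}S_{1/2}(A,\beta).\tag{4.2}$$
Let $E_0<E_1\leq\dots$ be the eigenvalues of $H^0$, let $Z=\sum e^{-\beta E_l}$, and let $q_{lm}$ be the matrix of $q_x$ in a basis of eigenvectors. The ground state of $H^0$ is even, so $q_{00}=0$. We have
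$$\chi_x(\beta)=Z^{-1}\sum_{l,m}|q_{lm}|^2\int_0^\beta e^{-(\beta-s)E_l-sE_m}\,ds .$$
The sum of the terms with $l=0$ or $m=0$ tends to $2\sum_{m\geq1}|q_{0m}|^2/(E_m-E_0)=2\chi_x(\infty)$. By convexity of the exponential, the sum of the other terms is at most $\beta Z^{-1}\sum_{l\geq1}e^{-\beta E_l}(q_x^2)_{ll}$, which tends to $0$. Thus $\chi_x(\beta)\to2\chi_x(\infty)$, and (1.4) for $\beta=\infty$ follows from (4.2). $\square$

For fixed $s$, the function $G_{xy}(s)$ also converges, as $\beta\to\infty$, to its value in the ground state. By (G) and Lemma 4.1, we have therefore, for all $0<\beta\leq\infty$:
$$G_{xy}(s)\ \text{is nonnegative, and nondecreasing in each coupling.}\tag{4.3}$$

## 5. Estimation of the local susceptibility. Proof of Theorems 1.2 and 1.4.

We recall the infrared bound of Fröhlich, Simon and Spencer [14], extended to the power law couplings by Fröhlich, Israel, Lieb and Simon [13] (see also [5]). Let $S_x\in\mathbb R^N$ be spins on the torus of even side $L$, with the same a priori measure at each site. This measure is assumed to decay faster than any Gaussian, and is otherwise arbitrary. Let the Gibbs weight be $\exp\big(\lambda\sum_{\{x,y\}}j^L(x-y)\,S_x\cdot S_y\big)$, with $\lambda>0$. Then, for each unit vector $e$ and each $k\neq0$ in the dual torus,
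$$\Big\langle\Big|L^{-d/2}\sum_xe^{ik\cdot x}\,e\cdot S_x\Big|^2\Big\rangle\leq\frac1{\lambda\,\varepsilon(k)} .\tag{5.1}$$

For the quantum model on the torus with couplings $Jj^L$, we set $\widehat G(k,s)=\sum_xe^{ik\cdot x}G_{0x}(s)$. By the spectral decomposition, this function of $s$ is nonnegative and convex. It is symmetric about $\beta/2$ if $\beta<\infty$, and nonincreasing if $\beta=\infty$. In both cases,
$$0\leq\widehat G(k,s)\leq\widehat G(k,0).\tag{5.2}$$
We set $\nu=1$ if $\beta<\infty$, and $\nu=\frac12$ if $\beta=\infty$. The next lemma is a form of the quantum infrared bound of Dyson, Lieb and Simon [10].

**Lemma 5.1.** *For $k\neq0$, we have $\displaystyle\int_0^\beta\widehat G(k,s)\,ds\leq\frac{\nu}{J\varepsilon(k)}$.*

*Proof.* Let $\beta<\infty$. In the double of section 4, with $b=0$, we regard $S_x=(\sigma_{x,i})_i$ as one spin of $\mathbb R^{2n}$. The couplings $\kappa$ are included in its a priori measure. We apply (5.1) with $\lambda=\delta J$ and $e=(2n)^{-1/2}(1,\dots,1)$. This gives
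$$\delta\sum_{i=0}^{2n-1}\widehat G^{(n)}(k,i\delta)\leq\frac1{J\varepsilon(k)},$$
and we let $n\to\infty$. By symmetry, the integral over $[0,\beta/2]$ is at most one half of the same bound. Fatou's lemma gives the case $\beta=\infty$. $\square$

**Proposition 5.2.** *Assume $(H_\beta)$ and $W<\infty$. Then $\chi_x(\beta)\leq\nu W/J$ for all $x\in\Lambda$.*

*Proof.* Suppose first that $J<J_c(\beta)$. By (4.3), $m_L$ is nondecreasing in $J$, so $m_L(\beta,J)\to0$ along a subsequence. For large $L$, the set $\Lambda$ embeds in the torus, and $J_{xy}\leq Jj^L(x-y)$. By (4.3), the function $G_x$ of $\Lambda$ is bounded by that of the torus, which is $L^{-d}\sum_k\widehat G(k,s)$.

Let $T\leq\beta$ be finite. We apply (5.2) to the term $k=0$, and we note that $L^{-d}\widehat G(0,0)=m_L$. We obtain
$$\int_0^TG_x(s)\,ds\leq T\,m_L(\beta,J)+L^{-d}\sum_{k\neq0}\int_0^T\widehat G(k,s)\,ds .\tag{5.3}$$
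We use Lemma 5.1 and let $L\to\infty$ along the subsequence. The Riemann sums of $1/\varepsilon$ converge, since $\varepsilon$ is continuous and comparable to a power of $|k|$ whose inverse is integrable. Thus the left side of (5.3) is at most $\nu W/J$.

If $J=J_c(\beta)$, we apply this result to the couplings $\theta J_{xy}$, with $\theta<1$, and let $\theta\to1$. This is legitimate because, for fixed $\Lambda$, the function $G_x$ depends continuously on the couplings. Finally we take $T=\beta$, or let $T\to\infty$ if $\beta=\infty$. $\square$

*End of the proof of Theorems 1.2 and 1.4.* By Theorem 1.1, Proposition 5.2 and the inequality $J_{xy}\leq Jj(x-y)$, we have
$$S_{1/2}(A,\beta)\leq2\nu W|\partial A| .$$
This is (1.7) and the first part of (1.9). In the pure state $\Phi_\beta$, the mutual information of the two groups of variables is $2S(A,\beta)$. The Gibbs state is obtained by tracing out one copy of each variable, and this cannot increase the mutual information. The second part of (1.9) follows. $\square$

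## 6. The two dimensional case. Proof of Theorem 1.3.

In this section $\Sigma=\{-1,1\}$. Since we cannot bound $\chi_x(\infty)$, we decouple $A$ from its complement only during a finite imaginary time. At the end of this time, we fix all the spins of $A$. The following variant of Proposition 3.1 gives the cost of this operation.

**Proposition 6.1.** *With the notations of section 3, let $X=X^1\cup X^2\cup P$ be a partition such that $P\cap X_0=\emptyset$. Then*
$$2\ln\frac{\|\Psi\|_1}{\|\Psi\|_2}\leq2\sum_{u\in X^1,\ v\in X^2}K_{uv}(\Gamma_u+\Gamma_v)+2\sum_{p\in P}\sqrt{\Gamma_p}\,.\tag{6.1}$$

*Proof.* For $P_1\subset P$ and $\tau\in\Sigma^{P_1}$, let $\Psi^\tau$ be the sum (3.2) restricted to $\sigma_{P_1}=\tau$. Up to a constant factor, it is the function associated to a ferromagnet on $X\setminus P_1$, with modified fields. By (G), the quantities $\Gamma_u$ of this ferromagnet are at most those of $\mathcal E$.

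Let $M$ be the first term in the right side of (6.1). By Proposition 3.1,
$$\|\Psi\|_1\leq\sum_{\tau\in\Sigma^P}\|\Psi^\tau\|_1\leq e^{M/2}\sum_{\tau\in\Sigma^P}\|\Psi^\tau\|_2 .\tag{6.2}$$

To estimate the last sum, we fix the spins of $P$ one at a time. Let $\tau\in\Sigma^{P_1}$ and $p\in P\setminus P_1$. In the double associated to $\Psi^\tau$, the spins $\sigma_p$ and $\sigma_{p'}$ have the same mean value $\mu$. By (DSS), their covariance is at most $\Gamma_p$. Therefore
$$\frac{\|\Psi^{\tau,\pm}\|_2^2}{\|\Psi^\tau\|_2^2}=\mathbb P(\sigma_p=\sigma_{p'}=\pm1)\leq\frac{(1\pm\mu)^2+\Gamma_p}4 .$$
Taking square roots and adding, we find
$$\|\Psi^{\tau,+}\|_2+\|\Psi^{\tau,-}\|_2\leq\big(1+\sqrt{\Gamma_p}\big)\|\Psi^\tau\|_2 .$$
By induction, the last sum in (6.2) is at most $\|\Psi\|_2\prod_{p\in P}(1+\sqrt{\Gamma_p})$, and (6.1) follows. $\square$

**Proposition 6.2.** *For the Ising model on any finite set, and for each $T>0$, we have*
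$$S_{1/2}(A,\infty)\leq\sum_{x\in A,\ y\notin A}J_{xy}\int_0^T(G_x+G_y)(s)\,ds+2\sum_{x\in A}G_x(T)^{1/2},\tag{6.3}$$
*where the functions $G_x$ are those of the ground state.*

*Proof.* Let $2T<\beta<\infty$, and let $m$ be the integer part of $T/2\delta$. For large $n$, we have $1\leq m<n/2$. We apply Proposition 6.1 to the ferromagnet of section 4, with
$$P=A\times\{m,\,n-m\},\qquad X^1=A\times\{i:\ i<m\ \text{ or }\ i>n-m\}.$$
No coupling $\kappa$ joins $X^1$ to $X^2$. The only couplings between them are the $c_i\delta J_{xy}$, at the levels $i<m$ and $i>n-m$. We let $n\to\infty$ as in section 4, and we use $G_x(\beta-s)=G_x(s)$. This bounds $S_{1/2}(A,\beta)$ by twice the right side of (6.3), computed at the inverse temperature $\beta$. Since $0\leq G_x\leq1$, we can let $\beta\to\infty$, and (4.2) gives the result. $\square$

**Lemma 6.3.** *Under the hypotheses of Theorem 1.3, if $\gamma=1$, there is an absolute constant $C$ such that, for all $T\geq1$ and $x\in\Lambda$,*
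$$\int_0^TG_x(s)\,ds\leq C\ln(2+T),\qquad G_x(T)\leq\frac{C\ln(2+T)}T .\tag{6.4}$$

*Proof.* We use an argument of Kennedy, Lieb and Shastry [19]. On the torus, let $\widehat q=L^{-1}\sum_xe^{ik\cdot x}q_x$, with $k\neq0$. Let $\rho$ be the spectral measure of $H^0-E_0$ in the vector $\widehat q\,\Phi^0$, so that $\widehat G(k,s)=\int e^{-sE}d\rho(E)$. Lemma 5.1 gives
$$\int E^{-1}d\rho(E)\leq\frac1{2J\varepsilon(k)} .$$
Since $H^0$ and $\Phi^0$ are real, and since $[q_x,[\sigma^1_x,q_x]]=-4\sigma_x^1$, we also have
$$\int E\,d\rho(E)=\tfrac12\big\langle\Phi^0,[\widehat q^{\,*},[H^0,\widehat q\,]]\Phi^0\big\rangle=2L^{-2}\sum_x\langle\Phi^0,\sigma_x^1\Phi^0\rangle\leq2 .$$
By the Cauchy–Schwarz inequality, $\widehat G(k,0)\leq(J\varepsilon(k))^{-1/2}$.

We insert this bound and that of Lemma 5.1 in (5.3), using (5.2). Then we pass to the limit as in the proof of Proposition 5.2, and find
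$$\int_0^TG_x(s)\,ds\leq\int_{[-\pi,\pi]^2}\min\Big(\frac1{2J\varepsilon(k)},\ \frac T{\sqrt{J\varepsilon(k)}}\Big)\frac{dk}{(2\pi)^2}.$$
In $(H_\infty)$ we may take $J=J_c(\infty)$, which is an absolute constant when $\gamma=1$. The region $|k|\leq1/T$ contributes at most $C$, and the rest at most $C\ln(2+T)$. This is the first inequality of (6.4). The second follows because $G_x$ is nonincreasing. $\square$

*End of the proof of Theorem 1.3.* Dividing $H$ by $\gamma$ does not change its ground state, so we may assume that $\gamma=1$. If $|\partial A|=0$, the entropy vanishes by Theorem 1.1. Otherwise $|\partial A|\geq1$, and we apply Proposition 6.2 with $T=|A|^3$. By Lemma 6.3,
$$S_{1/2}(A,\infty)\leq C|\partial A|\ln(2+|A|^3)+C|A|^{-1/2}\big(\ln(2+|A|^3)\big)^{1/2}.$$
The last term is bounded by an absolute constant, and (1.8) follows. $\square$
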